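\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\IN}{\mathbb N}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\Nm}{\mathrm N}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title[Ruzsa's conjecture over other rings]{Ruzsa's conjecture holds over $\IF_q[t]$ and over number fields of degree at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A self-map $f$ of a Dedekind domain is {\em congruence-preserving} if $x\equiv y\pmod\pp$ implies $f(x)\equiv f(y)\pmod\pp$ for every maximal ideal $\pp$. Maps of this kind give continuous self-maps of Kirch spaces. The Chinese Remainder Theorem produces continuum many of them at a certain critical rate of growth. For sequences of integers, Ruzsa conjectured that only polynomials have a smaller rate. We prove the corresponding statement, with a power saving in the error term, for the ring of integers of every number field other than $\IQ$ and for $\IF_q[t]$. The second result answers a question of Bell and Nguyen. We also show that it fails for maps of two variables.
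\end{abstract}

\maketitle

The topologies of Golomb \cite{Golomb} and Kirch \cite{Kirch} make the set of positive integers into a connected Hausdorff space by declaring suitable residue classes open. Both spaces are rigid. This was proved by Banakh, Spirito and Turek \cite{BSpT} for the first and by Banakh, Stelmakh and Turek \cite{BStT} for the second. Continuous self-maps behave quite differently: the Golomb space has continuum many of them \cite{BMT}. It is natural to ask how much rigidity survives for maps that respect residue classes but need not be invertible. Like the topologies themselves (see \cite{CLP}), this question makes sense over other rings.

Let $R$ be a Dedekind domain with infinitely many maximal ideals, which we call {\em primes}. For a prime $\pp$ let $\tau_\pp$ be the topology on $R^\bullet=R\setminus\{0\}$ generated by the cosets $x+\pp$ with $x\notin\pp$. The {\em Kirch space} of $R$ is the set $R^\bullet$ with the topology generated by all the $\tau_\pp$. We call a self-map of this space {\em primewise continuous} if it is continuous with respect to each $\tau_\pp$. Such maps are essentially the {\em congruence-preserving} maps $f:R\to R$ with $f^{-1}(0)=\{0\}$, where congruence-preserving means that $x-y\in\pp$ implies $f(x)-f(y)\in\pp$ for every prime $\pp$. We call $f$ a {\em polynomial} if it is given by a polynomial over the field of fractions of $R$.

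Congruence-preserving sequences of integers were studied by Hall \cite{Hall} and Ruzsa \cite{Ruzsa} in 1971. The $n$-th term of such a sequence is determined by the earlier terms modulo the product of the primes $p\le n$, which is $e^{n+o(n)}$. This leads to continuum many sequences of growth $e^{n+o(n)}$, and Ruzsa conjectured that the condition $\limsup|f(n)|^{1/n}<e$ forces $f$ to be a polynomial. (The original conjecture assumes congruences to all moduli; see \cite{DR} for the version with prime moduli.) Hall and Ruzsa obtained this conclusion with $e-1$ in place of $e$, Perelli and Zannier \cite{PZ} with $e^{0.66}$, and Zannier \cite{Zannier} with $e^{0.75}$. Further cases are treated in \cite{DR} and \cite{Delaygue}.

Bell and Nguyen \cite{BN} asked whether the analogue of Ruzsa's conjecture holds over $\IF_q[t]$, where the critical size of $\deg f(x)$ is of order $q^{\deg x}$. They proved that $f$ is a polynomial if $\deg f(x)<c\,q^{\deg x}/\deg x$ for all $x$ of large degree, where $c>0$ is a small explicit constant depending on $q$. We know of no earlier result of this type for maps defined on the integers of a number field of degree at least two.

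We determine the threshold in both settings. Let $\OO$ be the ring of integers of a number field $K$ of degree $d$, and fix any norm $\|\cdot\|$ on the real vector space $K\otimes_\IQ\IR$. The {\em critical modulus} $\mm(x)$ of $x\in\OO$ is the product of all primes modulo which $x$ is congruent to some $y\in\OO$ with $\|y\|<\|x\|$. Put $m(x)=\log\Nm\mm(x)$. This quantity is of exact order $\|x\|^d$ (Lemma~\ref{l:size}). We write $\log^+s=\log\max\{1,s\}$.

\begin{theorem}\label{t:number}
Assume that $d\ge2$. If a congruence-preserving map $f:\OO\to\OO$ satisfies
\begin{equation}\label{eq:number}
d\log^+\|f(x)\|\le m(x)-\|x\|^{d-1/4}+C
\end{equation}
for some constant $C$ and all $x$, then $f$ is a polynomial. On the other hand, there are continuum many congruence-preserving maps with $f^{-1}(0)=\{0\}$ and
$$d\log^+\|f(x)\|\le m(x)+O(\|x\|^{d-1}\log\|x\|)\quad\text{as }\|x\|\to\infty.$$
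\end{theorem}

For the Gaussian integers this gives the following counterpart of Ruzsa's constant.

\begin{corollary}\label{c:gauss}
A congruence-preserving map $f:\IZ[i]\to\IZ[i]$ with
$$\limsup_{|x|\to\infty}\frac{\log^+|f(x)|}{|x|^2}<1+\frac2\pi$$
is a polynomial. For continuum many congruence-preserving maps this upper limit equals $1+\frac2\pi$.
\end{corollary}

In $\IF_q[t]$ the critical modulus of an element of degree $n$ is the product $M_n$ of all monic irreducible polynomials of degree at most $n$. Its degree is $m_n=q^{n+1}/(q-1)+O(q^{n/2})$.

\begin{theorem}\label{t:function}
If a congruence-preserving map $f:\IF_q[t]\to\IF_q[t]$ satisfies
\begin{equation}\label{eq:function}
\deg f(x)\le m_n-3q^{(n+1)/2}+C
\end{equation}
for some constant $C$, all $n\ge0$ and all $x$ of degree $n$, then $f$ is a polynomial. On the other hand, there are continuum many congruence-preserving maps with $f^{-1}(0)=\{0\}$ and $\deg f(x)\le m_{\deg x}+1$ for all $x\ne0$.
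\end{theorem}

In particular, $f$ is a polynomial whenever $\limsup\deg f(x)/q^{\deg x}<q/(q-1)$. This answers the question of Bell and Nguyen with the optimal constant.

For pairs $(x,y)$ with $\max\{\deg x,\deg y\}=n$ the critical modulus is still $M_n$. So a congruence-preserving map of two variables of subcritical growth is still determined by finitely many of its values. It need not be a polynomial, however.

\begin{theorem}\label{t:two}
For every $q$ there is a map $g:\IF_q[t]^2\to\IF_q[t]$ that preserves congruences modulo all primes, is not a polynomial, and satisfies
$$\deg g(x,y)\le\Big(1-\frac{(q-1)^2}{q^3}\Big)\frac{q^{n+1}}{q-1}\quad\text{whenever }n=\max\{\deg x,\deg y\}\ge2.$$
\end{theorem}

Theorems~\ref{t:number} and \ref{t:function} have the following topological consequence.

\begin{corollary}\label{c:kirch}
Let $R$ be $\IF_q[t]$ or the ring of integers of a number field other than $\IQ$. Every nonconstant primewise continuous self-map of the Kirch space of $R$ that satisfies \eqref{eq:function} or \eqref{eq:number}, respectively, is a polynomial without constant term. At the critical rate of growth there are continuum many primewise continuous self-maps.
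\end{corollary}

The proofs are split into 17 lemmas. Theorem~\ref{t:number} combines two known constructions: the linear recurrences of Perelli and Zannier \cite{PZ} and the auxiliary algebraic relation of Bell and Nguyen \cite{BN}. The first lowers the growth of $f$ from $\exp O(\|x\|^d)$ to $\exp O(\|x\|\log\|x\|)$, and for $d\ge2$ this is enough to apply the second. The proof of Theorem~\ref{t:function} is different. We regard $f(x)$ as a polynomial in the coefficients of $x$, show that its total degree is bounded, and then identify its leading form. Our arguments do not cover the ring $\IZ$, nor the coordinate rings of other curves over $\IF_q$.

\section{Five classical results}

We begin with Siegel's lemma, see \cite[Lemma 2.9.1]{BG}.

\begin{theorem}[Siegel]\label{Siegel}
Let $N>M\ge1$ and $B\ge1$. A system of $M$ homogeneous linear equations in $N$ unknowns, with integer coefficients of absolute value at most $B$, has a nonzero integer solution whose entries have absolute value at most $(NB)^{M/(N-M)}$.
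\end{theorem}

In the next two statements $K$ is a number field of degree $d$. They can be found in \cite[Chapters V and XV]{Lang}.

\begin{theorem}[Minkowski]\label{Minkowski}
There is a constant $C_K$ such that each nonzero ideal $\aaa\subseteq\OO$ contains an element $\alpha\ne0$ with $|\sigma\alpha|\le C_K(\Nm\aaa)^{1/d}$ for all embeddings $\sigma:K\to\mathbb C$.
\end{theorem}

\begin{theorem}[Landau]\label{Landau}
We have $\sum_{\Nm\pp\le X}\log\Nm\pp\sim X$ as $X\to\infty$. In particular, infinitely many primes of $\OO$ have residue degree one.
\end{theorem}

Hecke's equidistribution theorem \cite{Hecke} is needed only for Corollary~\ref{c:gauss}. The {\em argument} of a prime of $\IZ[i]$ is the argument of a generator, taken modulo $\pi/2$.

\begin{theorem}[Hecke]\label{Hecke}
Let $I$ be an arc of length $|I|>0$ in $\IR/\frac\pi2\IZ$. The sum of $\log\Nm\pp$ over the primes of $\IZ[i]$ with $\Nm\pp\le X$ and argument in $I$ is asymptotic to $\frac2\pi|I|X$.
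\end{theorem}

Finally, we recall two facts about finite fields, see \cite[Chapters 2 and 3]{LN}.

\begin{theorem}[Gauss]\label{Gauss}
The polynomial $t^{q^n}-t$ is the product of the monic irreducible polynomials in $\IF_q[t]$ whose degree divides $n$. If $P$ is monic and irreducible of degree $k$, then $P(T)\equiv\prod_{j=0}^{k-1}(T-t^{q^j})$ modulo $P(t)$.
\end{theorem}

\section{Congruence-preserving maps and their moduli}

In this section $R$ is a Dedekind domain with infinitely many primes. The congruence-preserving maps $R\to R$ form a ring that contains $R[X]$ and is invariant under translations of the variable. The definition of a congruence-preserving map also makes sense for maps defined on a subset of $R$.

For a finite set $E\subset R$ and $x\in R\setminus E$, let $\mm(x,E)$ be the product of all primes containing $x-y$ for some $y\in E$.

\begin{proposition}\label{p:extend}
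Let $f:E\to R$ be congruence-preserving. The values $f(x)$ that extend $f$ to a congruence-preserving map on $E\cup\{x\}$ form exactly one residue class modulo $\mm(x,E)$. If $f$ vanishes on $E$, this is the zero class.
\end{proposition}

\begin{proof}
Each prime $\pp$ dividing $\mm(x,E)$ imposes the condition $f(x)\equiv f(y)\pmod\pp$, where $y\in E$ is congruent to $x$. This condition does not depend on the choice of $y$, and other primes impose no condition. Apply the Chinese Remainder Theorem.
\end{proof}

The next observation reduces Corollary~\ref{c:kirch} to Theorems~\ref{t:number} and \ref{t:function}, because the conditions \eqref{eq:number} and \eqref{eq:function} are preserved when $f$ is multiplied by a constant.

\begin{proposition}\label{p:kirch}
A congruence-preserving map $f:R\to R$ with $f^{-1}(0)=\{0\}$ is primewise continuous on $R^\bullet$. Conversely, if $f:R^\bullet\to R^\bullet$ is nonconstant and primewise continuous, then for some $\delta\in R^\bullet$ the map $\delta f$, extended by $0\mapsto0$, is congruence-preserving.
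\end{proposition}

\begin{proof}
The $\tau_\pp$-open sets are $R^\bullet$ and the unions of nonzero cosets of $\pp$. This gives the first assertion. For the converse, note that $f$ is constant modulo $\pp$ for only finitely many primes $\pp$, and choose $\delta\ne0$ in all of them. For any other prime $\pp$, the preimage of each nonzero coset of $\pp$ is a union of nonzero cosets. Hence $f$ maps $\pp\setminus\{0\}$ into $\pp$ and preserves congruences modulo $\pp$.
\end{proof}

\section{Proof of Theorem~\ref{t:number}}

Fix a $\IZ$-basis $\omega_1,\dots,\omega_d$ of $\OO$. For $\alpha\in\OO$ put $h(\alpha)=\max_\sigma\log^+|\sigma\alpha|$, where $\sigma$ runs over the complex embeddings of $K$. Then $h(\alpha)=\log^+\|\alpha\|+O(1)$, and
$$h(\alpha\beta)\le h(\alpha)+h(\beta),\qquad h(\alpha_1+\dots+\alpha_k)\le\log k+\max_ih(\alpha_i).$$
Taking the field norm, we see that
\begin{equation}\label{eq:liouville}
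d\,h(\alpha)\ge\log\Nm\aaa\quad\text{for every nonzero element $\alpha$ of an ideal $\aaa$.}
\end{equation}
Implied constants may depend on $K$, on the norm and on the basis. From Lemma~\ref{l:recurrence} onwards they may also depend on the map $f$.

We first record two facts from the geometry of numbers.

\begin{lemma}\label{l:lattice}
\begin{enumerate}
\item For $1\le s\le r$ there are $O(r^d)$ elements $w\in\OO$ with $\|w\|\le r$, and $O(sr^{d-1})$ elements with $r\le\|w\|\le r+s$.
\item Every residue class modulo a nonzero ideal $\aaa$ contains at least two nonzero elements $y$ with $\|y\|=O((\Nm\aaa)^{1/d})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Attach to each $w$ a translate of a fixed fundamental parallelotope of $\OO$. These translates have disjoint interiors and lie in the given ball or shell thickened by $O(1)$. Compare volumes.

(2) Take $\alpha\in\aaa$ as in Theorem~\ref{Minkowski}. After subtracting an element of $\alpha\OO\subseteq\aaa$, any element of $\OO$ takes the form $y=\alpha\sum_i\theta_i\omega_i$ with $0\le\theta_i<1$. The three elements $y$, $y+\alpha$, $y+2\alpha$ are of the required size, and at most one of them is zero.
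\end{proof}

The next two lemmas describe the size and the regularity of the critical modulus.

\begin{lemma}\label{l:size}
There are constants $c_1,c_2>0$ such that $c_1\|x\|^d\le m(x)\le c_2\|x\|^d$ for all but finitely many $x\in\OO$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:lattice}(2), there is $c>0$ such that every prime with $\Nm\pp\le c\|x\|^d$ divides $\mm(x)$. Every prime dividing $\mm(x)$ contains a nonzero element $x-y$ with $\|x-y\|<2\|x\|$, so it has $\Nm\pp=O(\|x\|^d)$. Now use Theorem~\ref{Landau}.
\end{proof}

\begin{lemma}\label{l:stable}
Let $x\in\OO$, $\|x\|\ge2$ and $1\le s\le\|x\|$. If $E\subseteq\OO\setminus\{x\}$ and $\|w\|\le\|x\|+s$ for all $w\in E$, then
$$\log\Nm\mm(x,E)\le m(x)+O(s\|x\|^{d-1}\log\|x\|).$$
The same upper bound holds for $m(x+z)$ whenever $z\in\OO$ and $2\|z\|\le s$.
\end{lemma}

\begin{proof}
A prime that divides $\mm(x,E)$ but not $\mm(x)$ contains $x-w$ for some $w\ne x$ with $\|x\|\le\|w\|\le\|x\|+s$. By Lemma~\ref{l:lattice}(1), there are $O(s\|x\|^{d-1})$ such elements $w$. For each of them, the primes containing $x-w$ contribute at most $\log|\Nm_{K/\IQ}(x-w)|=O(\log\|x\|)$.

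For the last assertion, observe that $\mm(x+z)=\mm(x,E)$ for the set $E=\{y-z:y\in\OO,\ \|y\|<\|x+z\|\}$.
\end{proof}

The second half of Theorem~\ref{t:number} now follows by the construction that Hall \cite{Hall} used for sequences.

\begin{lemma}\label{l:examples}
There are continuum many congruence-preserving maps $f:\OO\to\OO$ with $f^{-1}(0)=\{0\}$ and $d\log^+\|f(x)\|\le m(x)+O(\|x\|^{d-1}\log\|x\|)$ for $\|x\|\ge2$.
\end{lemma}

\begin{proof}
List $\OO$ as $x_0=0,x_1,x_2,\dots$ in order of nondecreasing $\|\cdot\|$, and put $f(0)=0$. Suppose that $f$ is defined on $E=\{x_0,\dots,x_{n-1}\}$. By Proposition~\ref{p:extend} and Lemma~\ref{l:lattice}(2), there are at least two permitted nonzero values $f(x_n)$ with $\|f(x_n)\|=O((\Nm\mm(x_n,E))^{1/d})$. Lemma~\ref{l:stable} with $s=1$ gives the growth bound.
\end{proof}

The following auxiliary construction will be applied twice.

\begin{lemma}\label{l:aux}
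For every $C_1>0$ the following holds for all sufficiently large $r$. Let $k=\lceil r^{2/3}\rceil$, and let $g_0,\dots,g_{k-1}:\OO\to\OO$ be congruence-preserving maps such that for all $j$
\begin{itemize}
\item[\textup{(i)}] $h(g_j(x))\le C_1r^d$ if $\|x\|<r$;
\item[\textup{(ii)}] $d\,h(g_j(x))\le m(x)-\frac12\|x\|^{d-1/4}$ if $\|x\|\ge r$.
\end{itemize}
Then there are polynomials $Q_0,\dots,Q_{k-1}\in\IZ[X]$, not all zero, such that $\sum_jQ_j(x)g_j(x)=0$ for all $x\in\OO$.
\end{lemma}

\begin{proof}
In this proof the implied constants may depend on $C_1$. Put $\ell=\lceil r^{d-1/3}\rceil$ and consider the map
$$u(x)=\sum_{j<k}\sum_{i<\ell}c_{ij}x^ig_j(x)$$
with $N=k\ell\ge r^{d+1/3}$ unknown integers $c_{ij}$. We require that $u(x)=0$ for $\|x\|<r$. In coordinates with respect to $\omega_1,\dots,\omega_d$, this is a system of $M=O(r^d)$ linear equations over $\IZ$. By (i), its coefficients are bounded by a number $B$ with $\log B=O(\ell\log r+r^d)=O(r^d)$. Since $M/(N-M)=O(r^{-1/3})$, Theorem~\ref{Siegel} provides a nonzero solution with $\log^+|c_{ij}|=O(r^{d-1/3})$.

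For $\|x\|\ge r$ we then have
\begin{align*}
h(u(x))&\le\log N+O(r^{d-1/3})+\ell\,h(x)+\max_jh(g_j(x))\\
&\le\max_jh(g_j(x))+O(\|x\|^{d-1/3}\log\|x\|).
\end{align*}
If $r$ is large, (ii) shows that $d\,h(u(x))<m(x)$ for all $x$ with $\|x\|\ge r$.

Suppose that $u\ne0$, and choose $x$ with $u(x)\ne0$ and $\|x\|$ minimal. Then $\|x\|\ge r$. The map $u$ is congruence-preserving, so $u(x)\in\mm(x)$ by Proposition~\ref{p:extend}. This contradicts \eqref{eq:liouville}. Hence $u=0$, and we take $Q_j=\sum_ic_{ij}X^i$.
\end{proof}

In Lemmas~\ref{l:recurrence}--\ref{l:finish} we assume that $d\ge2$ and that $f:\OO\to\OO$ is a congruence-preserving map satisfying \eqref{eq:number}. We lower the growth of $f$ in two steps.

\begin{lemma}\label{l:recurrence}
We have $h(f(x))=O(\|x\|\log\|x\|)$ as $\|x\|\to\infty$.
\end{lemma}

\begin{proof}
Fix $\omega\in\{\pm\omega_1,\dots,\pm\omega_d\}$. We check the hypotheses of Lemma~\ref{l:aux} for the maps $g_j(x)=f(x+j\omega)$ and large $r$. By \eqref{eq:number} and Lemma~\ref{l:size}, $h(f(y))=O(1+\|y\|^d)$ for all $y$. This gives (i) with $C_1$ independent of $r$. For $\|x\|\ge r$ we have $\|j\omega\|=O(\|x\|^{2/3})$. So \eqref{eq:number} and Lemma~\ref{l:stable} yield
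\begin{align*}
d\,h(g_j(x))&\le m(x+j\omega)-\|x+j\omega\|^{d-1/4}+O(1)\\
&\le m(x)+O(\|x\|^{d-1/3}\log\|x\|)-\tfrac34\|x\|^{d-1/4},
\end{align*}
which implies (ii).

Fix one sufficiently large $r$. In the relation given by Lemma~\ref{l:aux}, isolate the last term with $Q_j\ne0$ and translate the variable. We obtain
\begin{equation}\label{eq:rec}
P_0(x)f(x)=\sum_{j=1}^{k}P_j(x)f(x-j\omega)\qquad(x\in\OO),
\end{equation}
where $P_j\in\OO[X]$ and $P_0\ne0$. We have one such relation for each of the $2d$ choices of $\omega$, and we may take the same $k$ for all of them.

For $x=\sum_ix_i\omega_i$ with $x_i\in\IZ$ put $\nu(x)=\sum_i|x_i|$. Each $P_0$ is a polynomial in one variable, so it has finitely many zeros. Hence, if $\nu(x)$ is large, then $P_0(x)\ne0$ in all $2d$ relations, and $|x_i|\ge k$ for some $i$. Choose $\omega=\pm\omega_i$ according to the sign of $x_i$. Then $\nu(x-j\omega)<\nu(x)$ for $1\le j\le k$.

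We have $h(P_j(x))=O(\log\nu(x))$ for all $j$. Also $|\sigma P_0(x)|\ge e^{-(d-1)h(P_0(x))}$ for each $\sigma$, because $P_0(x)$ is a nonzero algebraic integer. Therefore \eqref{eq:rec} shows that the function $H(n)=\max\{h(f(x)):\nu(x)\le n\}$ satisfies $H(n)\le H(n-1)+O(\log n)$ for large $n$. Thus $H(n)=O(n\log n)$. It remains to note that $\nu(x)=O(\|x\|)$.
\end{proof}

The second step is the only place where the assumption $d\ge2$ is used.

\begin{lemma}\label{l:algebraic}
For positive integers $n\to\infty$ we have $h(f(n))=O(\log n)$.
\end{lemma}

\begin{proof}
This time we apply Lemma~\ref{l:aux} to the powers $g_j(x)=f(x)^j$, $0\le j<k$. By Lemma~\ref{l:recurrence},
$$h(g_j(x))=O(\rho^{5/3}\log\rho),\quad\text{where }\rho=\max\{r,\|x\|\}.$$
Since $d\ge2$, this gives (i). By the lower bound in Lemma~\ref{l:size}, it also gives (ii) for large $r$. So $\sum_jQ_j(x)f(x)^j=0$ on $\OO$ for some $Q_j\in\IZ[X]$, not all zero.

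For every large integer $n$, the polynomial $\sum_jQ_j(n)Y^j\in\IZ[Y]$ is nonzero, and all the numbers $\sigma f(n)$ are among its roots. Hence $|\sigma f(n)|\le1+\max_j|Q_j(n)|$.
\end{proof}

The proof of Theorem~\ref{t:number} is finished by the finite-difference argument of Hall and Ruzsa, followed by reduction modulo primes of degree one.

\begin{lemma}\label{l:finish}
The map $f$ is a polynomial.
\end{lemma}

\begin{proof}
Let $S$ be the shift $n\mapsto n+1$ acting on sequences, and put
$$b_n=((S-1)^nf)(0)=\sum_{i=0}^n(-1)^{n-i}\binom nif(i).$$
Lemma~\ref{l:algebraic} gives $h(b_n)\le n\log2+O(\log n)$.

Let $\pp$ lie above a rational prime $p\le n$. We have $(S-1)^p\equiv S^p-1\pmod p$, and $S^p-1$ annihilates $f$ modulo $\pp$. So $b_n\in\pp$. Consequently, $b_n$ is divisible by every rational prime $p\le n$ that is unramified in $K$. If $b_n\ne0$, then \eqref{eq:liouville} and the prime number theorem give $h(b_n)\ge n+o(n)$. As $\log2<1$, we conclude that $b_n=0$ for large $n$. Thus the polynomial $F=\sum_nb_n\binom Xn\in K[X]$ agrees with $f$ on the nonnegative integers.

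Now take any $x\in\OO$, and let $\pp$ be a prime of residue degree one at which the coefficients of $F$ are integral. There is an integer $n\ge0$ with $x\equiv n\pmod\pp$. Then $f(x)\equiv f(n)=F(n)\equiv F(x)\pmod\pp$. There are infinitely many such primes, so $f(x)=F(x)$.
\end{proof}

Corollary~\ref{c:gauss} follows from Theorem~\ref{t:number}, the countability of $K[X]$, and the next computation.

\begin{lemma}\label{l:gauss}
For $\OO=\IZ[i]$ and $\|x\|=|x|$ we have $m(x)\sim(2+\frac4\pi)|x|^2$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
A prime $\pp=\lambda\IZ[i]$ divides $\mm(x)$ if and only if $x/\lambda$ is strictly closer to some Gaussian integer than to $0$. This means that the real or the imaginary part of $x/\lambda$ exceeds $\frac12$ in absolute value. Let $\varphi\in[-\frac\pi4,\frac\pi4)$ be the argument of $x/\lambda$ modulo $\pi/2$. Then the condition reads $\Nm\pp<4|x|^2\cos^2\varphi$.

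Divide $\IR/\frac\pi2\IZ$ into finitely many short arcs and apply Theorem~\ref{Hecke} to each of them. As $\lambda$ varies with argument in one arc, the oscillation of $\cos^2\varphi$ is small, uniformly in $x$. Letting the length of the arcs tend to zero, we obtain
$$\lim_{|x|\to\infty}\frac{m(x)}{|x|^2}=\frac2\pi\int_{-\pi/4}^{\pi/4}4\cos^2\varphi\,d\varphi=2+\frac4\pi.\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{t:function}}

From now on $A=\IF_q[t]$, $K=\IF_q(t)$ and $V_n=\{x\in A:\deg x<n\}$, where $\deg0=-\infty$. The letter $P$ always denotes a monic irreducible polynomial.

\begin{lemma}\label{l:count}
For $n\ge1$ we have $q^n-2q^{n/2}<m_n-m_{n-1}\le q^n$.
\end{lemma}

\begin{proof}
Put $N_j=m_j-m_{j-1}$. Theorem~\ref{Gauss} gives $\sum_{j\mid n}N_j=q^n$. Hence $N_n\le q^n$, and $q^n-N_n\le\sum_{1\le j\le n/2}q^j<2q^{n/2}$.
\end{proof}

As before, the examples come from Proposition~\ref{p:extend}.

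\begin{lemma}\label{l:examples2}
There are continuum many congruence-preserving maps $f:A\to A$ with $f^{-1}(0)=\{0\}$ and $\deg f(x)\le m_{\deg x}+1$ for all $x\ne0$.
\end{lemma}

\begin{proof}
List $A$ in order of nondecreasing degree and put $f(0)=0$. If $\deg x=n$ and $E$ is the set of elements preceding $x$, then $\mm(x,E)$ divides $M_n$. So at least $q^2-1\ge3$ nonzero elements of degree at most $m_n+1$ are permitted as the value $f(x)$.
\end{proof}

Put $\mu_n=m_n-3q^{(n+1)/2}$. We call a congruence-preserving map $f:A\to A$ {\em admissible} if there is a constant $C$ such that $\deg f(x)\le\mu_n+C$ for all $n\ge0$ and all $x\in V_{n+1}$. By Lemma~\ref{l:count}, the sequence $(\mu_n)$ is eventually increasing and grows exponentially. Therefore every congruence-preserving map satisfying \eqref{eq:function} is admissible, and the admissible maps form an $A$-module that contains $A[X]$.

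We use the coefficients of $x=\sum_{i<n}a_it^i$ as coordinates on $V_n$. Every function $g:V_n\to K$ is represented by a unique polynomial in $a_0,\dots,a_{n-1}$ over $K$ that has degree less than $q$ in each variable. We call it the {\em reduced polynomial} of $g$. It equals
$$\sum_{y\in V_n}g(y)\prod_{i<n}\big(1-(a_i-y_i)^{q-1}\big),$$
where the $y_i$ are the coefficients of $y$. So its coefficients are $\IF_q$-linear combinations of the values of $g$. Hence a bound for the degrees of the values of $g$ also bounds the degrees of the coefficients. Likewise, two $A$-valued functions that are congruent modulo $P$ have congruent reduced polynomials.

The total degree of the reduced polynomial is the {\em weight} of $g$; this is the filtration that defines the Reed--Muller codes. A function on $A$ has weight at most $w$ if its restrictions to all the $V_n$ do.

\begin{lemma}\label{l:weight}
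Every admissible map $f$ has finite weight.
\end{lemma}

\begin{proof}
Choose $n_0$ such that $\deg f(x)<m_n$ for all $n\ge n_0$ and $x\in V_{n+1}$. Choose $w\ge0$ such that $f$ has weight at most $w$ on $V_{n_0}$. Suppose that $n\ge n_0$ and that $f$ has weight at most $w$ on $V_n$. We prove the same on $V_{n+1}$.

Let $\deg P\le n$. Taking the remainder modulo $P$ is an $\IF_q$-linear map $\pi_P:V_{n+1}\to V_n$, and $f\equiv f\circ\pi_P\pmod P$ on $V_{n+1}$. Neither a linear substitution nor the replacement of $a_i^q$ by $a_i$ increases the total degree. So $f\circ\pi_P$ has weight at most $w$.

Consequently, in the reduced polynomial of $f$ on $V_{n+1}$, the coefficient of each monomial of total degree greater than $w$ is divisible by every such $P$, and hence by $M_n$. This coefficient has degree less than $m_n$, so it is zero.
\end{proof}

To study the leading terms, we introduce the truncated polynomial algebra
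$$\Gamma_n=K[a_0,\dots,a_{n-1}]/(a_0^q,\dots,a_{n-1}^q).$$
The monomials of degree less than $q$ in each variable form a basis of $\Gamma_n$. Coefficients and congruences in $\Gamma_n$ always refer to this basis.

Fix $w\ge0$. For a function $g$ of weight at most $w$, let $\Phi_n(g)\in\Gamma_n$ be the homogeneous part of degree $w$ of its reduced polynomial on $V_n$. Replacing $a_i^q$ by $a_i$ strictly lowers the degree of a monomial, so we have the following rule.
\begin{itemize}
\item[$(*)$] If $g$ is represented on $V_n$ by any polynomial $G$ of total degree at most $w$, then $\Phi_n(g)$ is the image in $\Gamma_n$ of the homogeneous part of degree $w$ of $G$.
\end{itemize}

Let $T$ be a new variable, and put
$$X_n(T)=\sum_{i<n}a_iT^i,\qquad\Psi_n(T)=\prod_{j=0}^{n-1}(T-t^{q^j})=T^n-\sum_{i<n}s_{n,i}T^i.$$
The elements $s_{n,i}$ lie in $A$ and have degree at most $1+q+\dots+q^{n-1}$. Since $(a_i+s_{n,i}a_n)^q=0$ in $\Gamma_{n+1}$, the substitution $a_i\mapsto a_i+s_{n,i}a_n$ defines a homomorphism of $K$-algebras $\rho_n:\Gamma_n\to\Gamma_{n+1}$. Applying it to the coefficients of $X_n$, we get
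\begin{equation}\label{eq:rho}
\rho_n(X_n(T))=X_{n+1}(T)-a_n\Psi_n(T).
\end{equation}

The next lemma is the main step of the proof.

\begin{lemma}\label{l:leading}
If $f$ is admissible and has weight at most $w$, then $\Phi_{n+1}(f)=\rho_n(\Phi_n(f))$ for all sufficiently large $n$.
\end{lemma}

\begin{proof}
Both sides have coefficients in $A$. We show that they are congruent modulo $M_n$ and that their coefficients have degree less than $m_n$.

Let $\deg P=k\le n$. For $N\in\{n,n+1\}$, let $\lambda^{(N)}$ be the $k$-tuple of coefficients of the remainder of $X_N(T)$ modulo $P(T)$. Its entries are linear forms over $\IF_q$ in $a_0,\dots,a_{N-1}$. Let $G$ be the reduced polynomial of $f$ on $V_k$, and let $G_w$ be its homogeneous part of degree $w$. On $V_N$ the function $f$ is congruent to $G(\lambda^{(N)})$ modulo $P$. By $(*)$,
$$\Phi_n(f)\equiv G_w(\lambda^{(n)}),\qquad\Phi_{n+1}(f)\equiv G_w(\lambda^{(n+1)})\pmod P.$$
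By Theorem~\ref{Gauss}, $P(T)$ divides $\Psi_n(T)$ in $(A/PA)[T]$. So \eqref{eq:rho} gives $\rho_n(\lambda^{(n)})\equiv\lambda^{(n+1)}\pmod P$. Hence $\rho_n(\Phi_n(f))\equiv\Phi_{n+1}(f)\pmod P$. As $P$ was arbitrary, this congruence holds modulo $M_n$.

The coefficients of $\Phi_{n+1}(f)$ have degree at most $\mu_n+C$, which is less than $m_n$ for large $n$. Those of $\Phi_n(f)$ have degree at most $\mu_{n-1}+C$. When we apply $\rho_n$ to a monomial and expand, each factor $s_{n,i}$ comes with a factor $a_n$. Since $a_n^q=0$ in $\Gamma_{n+1}$, every surviving term contains at most $q-1$ factors $s_{n,i}$. Their product has degree at most
$$(q-1)(1+q+\dots+q^{n-1})=q^n-1.$$
By Lemma~\ref{l:count}, the coefficients of $\rho_n(\Phi_n(f))$ therefore have degree at most
$$m_{n-1}-3q^{n/2}+C+q^n-1<m_n-q^{n/2}+C.$$
This is less than $m_n$ for large $n$.
\end{proof}

An induction on the weight now completes the proof of Theorem~\ref{t:function}.

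\begin{lemma}\label{l:induction}
Every admissible map $f$ is a polynomial.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:weight}, $f$ has weight at most $w$ for some $w\ge0$. If $w=0$, then $f$ is constant. Let $w\ge1$, and assume that the lemma holds for admissible maps of weight at most $w-1$. Choose $n_0\ge1$ such that the conclusion of Lemma~\ref{l:leading} holds for all $n\ge n_0$.

The linear form $\xi_{n,j}=X_n(t^{q^j})$ represents the function $x\mapsto x^{q^j}$ on $V_n$. For $j<n$ we have $\Psi_n(t^{q^j})=0$, so \eqref{eq:rho} gives $\rho_n(\xi_{n,j})=\xi_{n+1,j}$.

By the Vandermonde determinant, the forms $\xi_{n_0,j}$ with $0\le j<n_0$ are a basis of the space of linear forms in $a_0,\dots,a_{n_0-1}$ over $K$. So there is a homogeneous polynomial $G$ of degree $w$ over $K$ (possibly zero) such that the equality
$$\Phi_n(f)=G(\xi_{n,0},\dots,\xi_{n,n_0-1})$$
holds in $\Gamma_n$ for $n=n_0$. By Lemma~\ref{l:leading}, it then holds for every $n\ge n_0$.

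Put $F(X)=G(X,X^q,\dots,X^{q^{n_0-1}})\in K[X]$. The function $F$ has weight at most $w$, and $(*)$ shows that $\Phi_n(F)=\Phi_n(f)$ for all $n\ge n_0$. Thus $f-F$ has weight at most $w-1$. Choose $\delta\in A\setminus\{0\}$ with $\delta F\in A[X]$. The map $\delta f-\delta F$ is admissible, so it is a polynomial by the inductive hypothesis. Hence $f$ is a polynomial.
\end{proof}

\section{Proof of Theorem~\ref{t:two}}

The estimate in Lemma~\ref{l:leading} depends on the fact that at most $q-1$ factors $s_{n,i}$ can occur in one term. With two variables more factors are available, and this leads to a counterexample.

For $x\in A$, expand the polynomial $x(T)$ in the basis $(\Psi_i)_{i\ge0}$ of $A[T]$:
$$x(T)=\sum_{i\ge0}E_i(x)\Psi_i(T),\qquad E_i(x)\in A.$$
The maps $E_i$ are the classical polynomials of Carlitz \cite{Carlitz}. We need the following properties.

\begin{lemma}\label{l:carlitz}
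\begin{enumerate}
\item The map $E_i$ is given by a polynomial of degree exactly $q^i$, whose coefficients are integral at every $P$ with $\deg P>i$.
\item Let $x=\sum_{j\le n}a_jt^j$ with $a_j\in\IF_q$. Then $E_i(x)=0$ for $i>n$, and $\deg E_i(x)\le(n-i)q^i$ for $i\le n$. Moreover, $E_n(x)=a_n$ and, if $n\ge2$,
$$\deg\big(E_{n-1}(x)-a_nt^{q^{n-1}}\big)\le q^{n-2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_j=t^{q^j}$. By Newton's interpolation formula, $E_i(x)$ is the divided difference of $x(T)$ at the points $t_0,\dots,t_i$. Since $x(t_j)=x^{q^j}$, this means that
$$E_i(x)=\sum_{j=0}^i x^{q^j}\prod_{\substack{0\le l\le i\\ l\ne j}}(t_j-t_l)^{-1}.$$
For $j>l$ we have $t_j-t_l=(t^{q^{j-l}}-t)^{q^l}$. So (1) follows from Theorem~\ref{Gauss}.

The divided difference of $T^j$ at $t_0,\dots,t_i$ is zero for $j<i$. For $j\ge i$ it is the complete homogeneous symmetric polynomial of degree $j-i$ in $t_0,\dots,t_i$. Together with the $\IF_q$-linearity of $E_i$, this gives (2). In particular, $E_{n-1}(x)=a_n(t_0+\dots+t_{n-1})+a_{n-1}$.
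\end{proof}

Put $L_i=\prod_{j=1}^i(t^{q^j}-t)$, with $L_0=1$, and define
$$g(x,y)=\sum_{i\ge0}(-1)^iL_i\,E_i(x)^{q-1}E_i(y).$$
For each pair $(x,y)\in A^2$ only finitely many terms are nonzero.

\begin{lemma}\label{l:g1}
The map $g$ preserves congruences modulo all primes and is not a polynomial.
\end{lemma}

\begin{proof}
Let $\deg P=k$. The terms with $i\ge k$ vanish modulo $P$, because $P$ divides $L_i$. The terms with $i<k$ are polynomials with coefficients integral at $P$, by Lemma~\ref{l:carlitz}(1). So $g$ preserves congruences modulo $P$.

For fixed $n$, the function $x\mapsto g(x,t^n)$ is a polynomial of degree exactly $(q-1)q^n$, since $E_n(t^n)=1$ and $E_i(t^n)=0$ for $i>n$. These degrees are unbounded, so $g$ is not a polynomial in two variables.
\end{proof}

The two largest terms of $g$ have critical size, but their leading parts cancel. This proves Theorem~\ref{t:two}.

\begin{lemma}\label{l:g2}
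Let $n=\max\{\deg x,\deg y\}\ge2$ and $b=q^{n+1}/(q-1)$. Then $\deg g(x,y)\le(1-(q-1)^2/q^3)\,b$.
\end{lemma}

\begin{proof}
We have $\deg L_i<q^{i+1}/(q-1)$. By Lemma~\ref{l:carlitz}(2), the term with index $i=n-j$ has degree at most
$$\frac{q^{i+1}}{q-1}+jq^{i+1}=\frac{1+j(q-1)}{q^j}\,b.$$
The right-hand side is nonincreasing in $j$. For $j\ge2$ it is at most $(1-(q-1)^2/q^2)\,b$, which is below the required bound.

Let $\alpha,\beta\in\IF_q$ be the coefficients of $t^n$ in $x$ and $y$. The sum of the terms with indices $n$ and $n-1$ equals
$$(-1)^nL_{n-1}\Big((t^{q^n}-t)\alpha^{q-1}\beta-E_{n-1}(x)^{q-1}E_{n-1}(y)\Big).$$
By Lemma~\ref{l:carlitz}(2), the product $E_{n-1}(x)^{q-1}E_{n-1}(y)$ differs from $\alpha^{q-1}\beta\,t^{q^n}$ by a polynomial of degree at most $(q-1)q^{n-1}+q^{n-2}$. So the sum of these two terms has degree at most
$$\frac{q^n}{q-1}+(q-1)q^{n-1}+q^{n-2}=b-(q-1)q^{n-2}=\Big(1-\frac{(q-1)^2}{q^3}\Big)b.\qedhere$$
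\end{proof}

\begin{thebibliography}{99}

\bibitem{BMT} T.~Banakh, J.~Mioduszewski, S.~Turek, {\em On continuous self-maps and homeomorphisms of the Golomb space}, Comment. Math. Univ. Carolin. {\bf 59} (2018), 423--442.

\bibitem{BSpT} T.~Banakh, D.~Spirito, S.~Turek, {\em The Golomb space is topologically rigid}, Comment. Math. Univ. Carolin. {\bf 62} (2021), 347--360.

\bibitem{BStT} T.~Banakh, Ya.~Stelmakh, S.~Turek, {\em The Kirch space is topologically rigid}, Topology Appl. {\bf 304} (2021), 107782.

\bibitem{BN} J.P.~Bell, K.D.~Nguyen, {\em An analogue of Ruzsa's conjecture for polynomials over finite fields}, J. Combin. Theory Ser. A {\bf 178} (2021), 105337.

\bibitem{BG} E.~Bombieri, W.~Gubler, {\em Heights in Diophantine Geometry}, Cambridge Univ. Press, 2006.

\bibitem{Carlitz} L.~Carlitz, {\em On certain functions connected with polynomials in a Galois field}, Duke Math. J. {\bf 1} (1935), 137--168.

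\bibitem{CLP} P.L.~Clark, N.~Lebowitz-Lockard, P.~Pollack, {\em A note on Golomb topologies}, Quaest. Math. {\bf 42} (2019), 73--86.

\bibitem{Delaygue} \'E.~Delaygue, {\em On Ruzsa's conjecture on congruence preserving functions}, arXiv:2502.13068.

\bibitem{DR} \'E.~Delaygue, T.~Rivoal, {\em On primary pseudo-polynomials (around Ruzsa's conjecture)}, arXiv:2102.01534.

\bibitem{Golomb} S.~Golomb, {\em A connected topology for the integers}, Amer. Math. Monthly {\bf 66} (1959), 663--665.

\bibitem{Hall} R.R.~Hall, {\em On pseudo-polynomials}, Mathematika {\bf 18} (1971), 71--77.

\bibitem{Hecke} E.~Hecke, {\em Eine neue Art von Zetafunktionen und ihre Beziehungen zur Verteilung der Primzahlen, II}, Math. Z. {\bf 6} (1920), 11--51.

\bibitem{Kirch} A.M.~Kirch, {\em A countable, connected, locally connected Hausdorff space}, Amer. Math. Monthly {\bf 76} (1969), 169--171.

\bibitem{Lang} S.~Lang, {\em Algebraic Number Theory}, 2nd ed., Springer, 1994.

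\bibitem{LN} R.~Lidl, H.~Niederreiter, {\em Finite Fields}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem{PZ} A.~Perelli, U.~Zannier, {\em On recurrent mod $p$ sequences}, J. Reine Angew. Math. {\bf 348} (1984), 135--146.

\bibitem{Ruzsa} I.Z.~Ruzsa, {\em On congruence-preserving functions} (Hungarian), Mat. Lapok {\bf 22} (1971), 125--134.

\bibitem{Zannier} U.~Zannier, {\em On periodic mod $p$ sequences and $G$-functions (on a conjecture of Ruzsa)}, Manuscripta Math. {\bf 90} (1996), 391--402.

\end{thebibliography}

\end{document}
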